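\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ba}{\backslash}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Horospherical measures beyond the minimal set]{Horospherical invariant measures in higher rank: beyond the minimal set}
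\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Zariski dense relatively Borel Anosov subgroup $\Ga<G$, Choi and Kim classified the horospherical invariant Radon measures that are supported on the minimal set $\E_\Ga\subset\Ga\ba G$. We study the problem without this assumption on the support.

For Zariski dense Hitchin and cusped Hitchin subgroups of $\SL(d,\R)$, we list all invariant ergodic Radon measures of all horospherical subgroups on the whole of $\Ga\ba G$. They are the components of Burger--Roblin measures and the measures on closed orbits. The same dichotomy holds for Zariski dense hyperconvex Borel Anosov subgroups of any semisimple real algebraic group. For an arbitrary Borel transverse subgroup, every ergodic measure not supported on a closed orbit comes from a unique measure on $\E_\Ga$ through a unique element of the Weyl group. This gives a necessary and sufficient condition for all recurrence to take place in $\E_\Ga$. An example shows that the dichotomy fails for general Borel Anosov subgroups.
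\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Horospherical actions were the first unipotent actions whose invariant measures could be classified, and they remain the best understood ones in infinite volume. This paper is about the part of a higher-rank homogeneous space that the existing classifications leave out.

Let $G$ be a connected semisimple real algebraic group, $P=MAN$ a minimal parabolic subgroup, and $\Ga<G$ a discrete subgroup. A \emph{horospherical subgroup} is the unipotent radical of a proper parabolic subgroup. The maximal ones are the conjugates of $N$. When $\Ga$ is a lattice, the measures on $\Ga\ba G$ invariant under such subgroups are described by the theorems of Furstenberg \cite{Fur}, Veech \cite{Vee}, Dani \cite{Dani} and Ratner \cite{Rat}.

Suppose now that $\Ga$ is Zariski dense and has infinite covolume. In rank one, for geometrically finite $\Ga$, the answer is due to Burger \cite{Bur}, Roblin \cite{Rob} and Winter \cite{Win}: an ergodic Radon measure is the Burger--Roblin measure or lives on a closed $NM$-orbit. In higher rank, Burger--Roblin measures were introduced by Edwards--Lee--Oh \cite{ELO}. Their ergodic components were found by Lee--Oh \cite{LO1,LO2} and Kim \cite{Kim}. After a partial classification by Landesberg--Lee--Lindenstrauss--Oh \cite{LLLO}, Choi and Kim \cite{CK} proved the theorem that is our starting point.

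\subsection{Work of Choi--Kim and the problem}

Let $\F=G/P$, let $w_0$ be the longest element of the Weyl group $W$, and write
$$g^+=gP,\qquad g^-=gw_0P \qquad (g\in G).$$
Two flags are \emph{opposite} if they form a pair $(g^+,g^-)$. Let $\Delta$ be the set of simple roots and $\kappa:G\to\fa^+$ the Cartan projection. We call $\Ga$ \emph{Borel transverse} if $\alpha(\kappa(\ga))\to\infty$ as $\ga\to\infty$ in $\Ga$ for every $\alpha\in\Delta$, and distinct points of its limit set $\La\subset\F$ are opposite. We always assume $\#\La\ge3$. Such a group is \emph{Borel Anosov} if it is hyperbolic with boundary equivariantly homeomorphic to $\La$. It is \emph{relatively Borel Anosov} if the same holds for a relatively hyperbolic structure and its Bowditch boundary. In that case each point of $\La$ is conical or parabolic. Put
$$\E_\Ga=\{[g]\in\Ga\ba G: g^+\in\La\}.$$
For Zariski dense $\Ga$, this is the unique $P$-minimal set \cite{Ben}.

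A Patterson--Sullivan measure $\nu$ on $\La$ of dimension $\psi\in\fa^*$ defines the Burger--Roblin measure $e^{\psi(u)}\,d\hat\nu(k)\,du\,dn$ in the Iwasawa coordinates $g=k(\exp u)n$, where $\hat\nu$ is the $M$-invariant lift of $\nu$. By a \emph{Burger--Roblin component} we mean the restriction of such a measure, with $\nu$ of divergence type, to a $P^\circ$-minimal set. For the groups in the next theorem, these measures are $N$-ergodic \cite{LO2,Kim}.

\begin{theorem}[{\cite[Theorems 1.13 and 6.6, Proposition 5.16]{CK}}]\label{thm:CK}
Let $\Ga<G$ be Zariski dense and relatively Borel Anosov, and let $\mu$ be an $N$-invariant ergodic Radon measure on $\E_\Ga$. If $g^+$ is conical for $\mu$-a.e.\ $[g]$, then $\mu$ is a multiple of a Burger--Roblin component. Otherwise $\mu$ is supported on a closed $NM$-orbit. Every orbit $[g]NM$ with $g^+$ parabolic is closed.
\end{theorem}

If $G$ is a product of rank one groups, then all orbits outside $\E_\Ga$ are closed \cite[Section 4.4]{CK0}, so Theorem \ref{thm:CK} describes all of $\Ga\ba G$. Choi and Kim point out that the argument for this breaks down in other groups \cite[Remarks 1.7 and 4.2]{CK}. Lee and Oh \cite{LO3} determined which conformal measures of a Borel Anosov group are supported on $\La$, but an invariant measure outside $\E_\Ga$ need not come from a conformal measure. So the following was left open.

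\begin{problem}\label{prob}
Let $\Ga$ be Zariski dense and relatively Borel Anosov. Is every $N$-invariant ergodic Radon measure on the whole space $\Ga\ba G$ either a multiple of a Burger--Roblin component or supported on a closed $NM$-orbit? What happens for smaller horospherical subgroups?
\end{problem}

\subsection{Main result for Hitchin subgroups}

Following \cite{CZZ}, a \emph{Hitchin subgroup} of $\SL(d,\R)$ is the image of a representation of a finitely generated non-elementary Fuchsian group whose limit set admits a continuous, equivariant, positive map to $\F$. This includes the classical Hitchin representations of closed surface groups \cite{Lab,FG} and the cusped Hitchin representations. All these groups are relatively Borel Anosov \cite{CZZ}.

\begin{theorem}\label{thm:Hitchin}
Let $d\ge3$ and let $\Ga<G=\SL(d,\R)$ be a Zariski dense Hitchin subgroup, possibly cusped.
\begin{enumerate}
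\item An orbit $[g]N$ is closed if and only if $g^+$ is not a conical limit point. Up to constant multiples, the $N$-invariant ergodic Radon measures on $\Ga\ba G$ are exactly the invariant measures on these orbits and the Burger--Roblin components.
\item If $U$ is a non-maximal horospherical subgroup, then every $U$-orbit in $\Ga\ba G$ is closed. The $U$-invariant ergodic Radon measures are exactly the invariant measures on the orbits.
\end{enumerate}
\end{theorem}

This is the analogue of Dani's theorem for these spaces. To our knowledge, it is the first complete classification for Zariski dense subgroups of infinite covolume in a simple group of higher rank.

\subsection{Hyperconvex subgroups}

Now let $G$ be arbitrary. For $\alpha\in\Delta$, let $U_\alpha$ be the normal subgroup of $N$ whose Lie algebra is the sum of the positive root spaces other than $\mathfrak g_\alpha$ and $\mathfrak g_{2\alpha}$. Every non-maximal horospherical subgroup is conjugate into some $U_\alpha$. Let $\chi_\alpha:N\to N/U_\alpha$ be the quotient map. A flag opposite to $g^+$ equals $(gn)^-$ for a unique $n\in N$, and we define the \emph{tangent projection}
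$$\pi_g^\alpha\big((gn)^-\big)=\chi_\alpha(n).$$
In $\SL(d,\R)$, for the $k$-th simple root and $x=g^+$, this is an affine coordinate for the point of $\mathbb P(x^{k+1}/x^{k-1})$ defined by the line $y^{d-k}\cap x^{k+1}$.

\begin{definition}\label{def:fold}
Let $\Ga$ be Borel transverse.
\begin{enumerate}
\item $\Ga$ is \emph{hyperconvex} if $\pi_g^\alpha$ is injective on $\La\sm\{g^+\}$ whenever $g^+\in\La$ and $\alpha\in\Delta$.
\item A point $x=g^+\in\La$ is \emph{$\alpha$-folded} if, for every $y\in\La\sm\{x\}$, there are $y_j\in\La\sm\{x\}$ with $y_j\to x$ and $\pi_g^\alpha(y_j)\to\pi_g^\alpha(y)$. We call $\Ga$ \emph{unfolded} if no point of $\La$ is $\alpha$-folded for any $\alpha$.
\end{enumerate}
\end{definition}

In $\SL(d)$, hyperconvexity is Labourie's property (H) \cite{Lab}. It was studied further by Pozzetti--Sambarino--Wienhard \cite{PSW}, and by Farre--Pozzetti--Viaggi \cite{FPV} under the name of full hyperconvexity. Hyperconvex Borel Anosov subgroups are unfolded, and so are all Hitchin subgroups (Section \ref{sec:fold}).

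\begin{theorem}\label{thm:main}
Let $\Ga<G$ be a Zariski dense, unfolded, relatively Borel Anosov subgroup, for instance a Zariski dense hyperconvex Borel Anosov subgroup.
\begin{enumerate}
\item Every $N$-invariant ergodic Radon measure on $\Ga\ba G$ is a multiple of a Burger--Roblin component or is supported on a closed $NM$-orbit.
\item Let $U$ be a non-maximal horospherical subgroup, or any closed subgroup of some $U_\alpha$. Then every $U$-invariant ergodic Radon measure on $\Ga\ba G$ is supported on a closed $U$-orbit.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex}
Hyperconvexity is an open condition on Borel Anosov representations. It holds for Hitchin representations of closed surface groups into any split group, and for their small complex deformations. In any $G$, it holds for Schottky groups generated by high powers of loxodromic elements in general position. In a product of rank one groups it always holds. See Section \ref{subsec:ex}.
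\end{example}

\subsection{Arbitrary Borel transverse subgroups}

Without hyperconvexity we can still locate every ergodic measure. Fix a representative in $G$ of each $w\in W$, and put
$$N_w=N\cap wNw^{-1},\qquad q_w:G/N_w\to G/N,\quad gN_w\mapsto gwN .$$
For a closed subgroup $U<N$, we identify $U$-invariant Radon measures on $\Ga\ba G$ with $\Ga$-invariant Radon measures on $G/U$. In these terms, the push-forward by $q_w$ is a measure-theoretic form of the classical intertwining integral.

\begin{theorem}\label{thm:structure}
Let $\Ga<G$ be Borel transverse, and let $\mu$ be an $N$-invariant ergodic Radon measure on $\Ga\ba G$ that is not supported on a closed $N$-orbit. Then there is a unique pair $(w,\lambda)$, with $w\in W$ and $\lambda$ an $N_w$-invariant Radon measure on $\E_\Ga$, such that
$$\mu=(q_w)_*\lambda .$$
The measure $\lambda$ is ergodic, and $w=e$ if and only if $\mu$ is supported on $\E_\Ga$. For $\lambda$-a.e.\ $[g]$, the point $g^+$ is $\alpha$-folded for every $\alpha\in\Delta$ with $w^{-1}\alpha<0$.
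\end{theorem}

A point $[g]$ is \emph{$U$-recurrent} if $[g]u_j\to[g]$ for some $u_j\to\infty$ in $U$. The next result decides, in terms of the dynamics on $\E_\Ga$ alone, whether there is recurrence elsewhere.

\begin{theorem}\label{thm:criterion}
For a Borel transverse subgroup $\Ga<G$, the following are equivalent:
\begin{enumerate}
\item every $N$-recurrent point of $\Ga\ba G$ lies in $\E_\Ga$;
\item no $U_\alpha$, $\alpha\in\Delta$, has a recurrent point in $\E_\Ga$;
\item no $U_\alpha$, $\alpha\in\Delta$, has a recurrent point in $\Ga\ba G$.
\end{enumerate}
These conditions hold if $\Ga$ is unfolded, and they can replace that hypothesis in Theorem \ref{thm:main}.
\end{theorem}

Condition (3) passes to subgroups. Hence (1) also holds for every non-elementary subgroup of an unfolded group, finitely generated or not.

Some hypothesis is needed in Theorem \ref{thm:main}. The answer to the first question of Problem \ref{prob} is negative in general, and the $A$-quasi-invariance on which \cite{CK} rests can fail completely outside $\E_\Ga$.

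\begin{theorem}\label{thm:counter}
There are a Zariski dense Borel Anosov subgroup $\Ga<G=\SL(3,\R)$ and an $N$-invariant ergodic Radon measure $\mu$ on $\Ga\ba G$ with the following properties. It gives zero mass to $\E_\Ga$ and to every $NM$-orbit, and its translates by the elements of $A$ are pairwise singular.
\end{theorem}

\begin{remark}
Theorem \ref{thm:criterion} is an exact criterion for recurrence. We do not know whether recurrence outside $\E_\Ga$ always produces a \emph{Radon} measure that violates the dichotomy. We do not classify the measures $\lambda$ of Theorem \ref{thm:structure} when $w\ne e$. We also claim nothing about the spaces attached in \cite{CK} to non-minimal parabolic subgroups.
\end{remark}

\subsection{On the proof}

A measure on $G/N$ that is not supported over $\La$ has no visible relation to the limit set. We create one from the amenability of $N$, which gives an equivariant map from $G/N$ to the probability measures on $\La$. This step is due to Zimmer \cite{Zim}, and its use to single out boundary points follows Adams \cite{Ada}.

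The observation specific to our setting is that a point of $G/N$ and two distinct limit flags together determine an element of $G$, where $\Ga$ acts properly. So, unless the measure sits on one orbit, almost every $\xi\in G/N$ selects exactly one limit flag. The Bruhat position of $\xi$ relative to this flag is the element $w$ in Theorem \ref{thm:structure}. If $w\ne e$, the measure lifts to a recurrent measure for a subgroup of some $U_\alpha$, and such recurrence forces a tangent projection to fold.

For Hitchin subgroups we give a separate argument, based on Lusztig's total positivity \cite{Lus}, which shows that every orbit outside $\E_\Ga$ is closed. Theorem \ref{thm:CK} is used only for measures on $\E_\Ga$.

\subsection{Organization}

Section \ref{sec:prelim} collects facts about flags and recurrence. Section \ref{sec:fold} relates recurrence to tangent projections. Section \ref{sec:closed} treats closed orbits for Hitchin subgroups, and Section \ref{sec:boundary} constructs the boundary map. The theorems above are proved in Section \ref{sec:MC}.

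\subsection{Notation}

Measures are non-zero and $\sigma$-finite. Measurable equivariant maps are only required to be defined almost everywhere. We write $\Prob(X)$ for the set of probability measures on $X$. From now on $\Ga$ is Borel transverse.

\section{Flags and horospherical foliations}\label{sec:prelim}

\subsection{Relative positions}

Since $N$ acts simply transitively on the flags opposite to $P$, the map
\begin{equation}\label{eq:frame}
G\longrightarrow\{(hN,y)\in G/N\times\F: y\text{ is opposite to }h^+\},\qquad g\mapsto(gN,g^-),
\end{equation}
is a $G$-equivariant homeomorphism.

By the Bruhat decomposition, the $G$-orbits in $G/N\times\F$ are those of the points $(wN,P)$, $w\in W$. The stabilizer of $(wN,P)$ is $wNw^{-1}\cap P=N_w$. Thus the maps $gN_w\mapsto(gwN,g^+)$ give an equivariant Borel isomorphism
\begin{equation}\label{eq:Bruhat}
\bigsqcup_{w\in W}Y_w\;\cong\; G/N\times\La,\qquad Y_w:=\{gN_w: g^+\in\La\},
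\end{equation}
whose first component is $q_w$. The roots of $N_w$ are the $\beta>0$ with $w^{-1}\beta>0$. Therefore
\begin{equation}\label{eq:Nw}
N_w<U_\alpha\quad\text{whenever }\alpha\in\Delta\text{ and }w^{-1}\alpha<0 .
\end{equation}
Every $w\ne e$ admits such an $\alpha$. For the simple reflection $s_\alpha$ we have $N_{s_\alpha}=U_\alpha$.

The value $\pi_g^\alpha(y)$ depends only on $(gU_\alpha,y)$, is continuous in this pair, and satisfies $\pi^\alpha_{hg}(hy)=\pi^\alpha_g(y)$ for $h\in G$. Replacing $g$ by $gp$ with $p\in P$ composes $\pi_g^\alpha$ with a homeomorphism of $N/U_\alpha$. For $p\in N$ this homeomorphism is a left translation. In particular, Definition \ref{def:fold} depends only on $g^+$, not on $g$.

\subsection{Limit sets}

We use three standard facts.
\begin{itemize}
\item The action of $\Ga$ on $\La$ is a convergence action \cite{KLP}. That is, every sequence of distinct elements $\ga_j$ has a subsequence for which there are $x,x'\in\La$ with $\ga_j^{-1}y\to x$ for all $y\in\La\sm\{x'\}$.
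\item If $\Ga$ is Borel Anosov, it acts cocompactly on the triples of distinct points of $\La$, as every hyperbolic group does on its boundary.
\item If $\Ga$ is Zariski dense, then $\La$ is Zariski dense in $\F$ \cite{Ben}.
\end{itemize}

\subsection{Recurrence}

Let $U<N$ be a closed subgroup. It is unimodular, so $U$-invariant Radon measures on $\Ga\ba G$ correspond to $\Ga$-invariant Radon measures on $G/U$. This correspondence preserves ergodicity, and closed orbits correspond to closed orbits. The point $[g]$ is $U$-recurrent if and only if $\xi=gU$ is \emph{recurrent}, meaning that $\ga_j\xi\to\xi$ for a sequence of distinct $\ga_j\in\Ga$. Continuous equivariant maps send recurrent points to recurrent points.

We call a quasi-invariant ergodic measure on $G/U$ \emph{dissipative} if it is carried by a single orbit with finite stabilizers.

\begin{lemma}\label{lem:diss}
Let $\mu$ be a $\Ga$-quasi-invariant ergodic measure on $G/U$.
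\begin{enumerate}
\item If there is a measurable equivariant map $p:G/U\to\Prob(\Ga)$, then $\mu$ is dissipative.
\item If $\mu$ is not dissipative, then $\mu$-a.e.\ point is recurrent.
\item If $\mu$ is invariant, Radon and dissipative, then it is supported on a closed orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S(\xi)\subset\Ga$ be the finite set on which $p(\xi)$ is maximal. Then $S(\ga\xi)=\ga S(\xi)$, so the stabilizer of $\xi$ is finite. The finite subset $S(\xi)^{-1}\xi$ of the orbit of $\xi$ is an invariant function of $\xi$. By ergodicity it is almost everywhere constant, so $\mu$ is carried by one orbit.

(2) Fix a countable basis of the topology. If $\xi$ is not recurrent, then $S_O(\xi)=\{\ga:\ga^{-1}\xi\in O\}$ is finite and non-empty for some $O$ in the basis. For each $O$, this is an invariant condition on $\xi$. If the non-recurrent points have positive measure, then one $O$ works almost everywhere. Now apply (1) to the uniform measure on $S_O(\xi)$.

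(3) All points of the orbit have the same positive mass, so a compact set contains only finitely many of them.
\end{proof}

\section{Folded limit points}\label{sec:fold}

\subsection{Recurrence and folding}

\begin{lemma}\label{lem:fold}
If $x=g^+\in\La$ and $gU_\alpha$ is recurrent, then $x$ is $\alpha$-folded.
\end{lemma}

\begin{proof}
Let $\ga_jgU_\alpha\to gU_\alpha$ with the $\ga_j$ distinct. Given $y\in\La\sm\{x\}$, put $y_j=\ga_j^{-1}y$. Since $\ga_jx\to x$, we have $y_j\neq x$ for large $j$, and
$$\pi_g^\alpha(y_j)=\pi^\alpha_{\ga_jg}(y)\longrightarrow\pi_g^\alpha(y).$$
It remains to show that $y_j\to x$. Suppose that a subsequence converges to $y'\in\La\sm\{x\}$. Let $h_j\in G$ correspond to $(gN,y_j)$ under \eqref{eq:frame}. Then $h_j$ converges, because $y'$ is opposite to $x$. The element $\ga_jh_j$ corresponds to $(\ga_jgN,y)$, which tends to $(gN,y)$, so $\ga_jh_j$ converges too. Hence $\ga_j$ converges in $G$, contrary to discreteness.
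\end{proof}

\subsection{Hyperconvex Anosov subgroups}

\begin{proposition}\label{prop:hyp}
A hyperconvex Borel Anosov subgroup is unfolded.
\end{proposition}

\begin{proof}
Suppose that $x\in\La$ is $\alpha$-folded, and choose $g$ with $g^+=x$ and $g^-\in\La$. There are points $y_j=(gn_j)^-\in\La$ with $y_j\to x$ and $\chi_\alpha(n_j)$ bounded. Note that $n_j\to\infty$ in $N$. We pass to subsequences freely.

By cocompactness, there are $\ga_j\in\Ga$ such that $\ga_j(g^+,g^-,y_j)$ converges to a triple of distinct points of $\La$. The space of opposite pairs is $G/MA$, and $M$ is compact. So there are $b_j\in A$ such that $h_j:=\ga_jgb_j$ converges to some $h\in G$. Since $\ga_jy_j=(h_j\,b_j^{-1}n_jb_j)^-$, the homeomorphism \eqref{eq:frame} shows that $b_j^{-1}n_jb_j$ converges to some $n\in N$. The limit triple is $(h^+,h^-,(hn)^-)$.

As $n_j\to\infty$, we have $b_j\to\infty$. We may assume $\log b_j\in w\fa^+$ for a fixed $w\in W$. We have $\ga_j^{-1}=gb_jh_j^{-1}$, and $\Ga$ is Borel transverse. Hence the distance from $\log b_j$ to the walls tends to infinity, and $\ga_j^{-1}$ converges to the flag $gwP$, which therefore lies in $\La$. This flag is equal or opposite to $g^+$, so $w\in\{e,w_0\}$. If $w=w_0$, then $n_j=b_j(b_j^{-1}n_jb_j)b_j^{-1}\to e$, which is false. So $w=e$ and $\alpha(\log b_j)\to+\infty$.

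It follows that $\chi_\alpha(n)=\lim b_j^{-1}\chi_\alpha(n_j)b_j$ is trivial. Thus $\pi_h^\alpha$ takes the same value at the distinct limit points $h^-$ and $(hn)^-$, contradicting hyperconvexity.
\end{proof}

\subsection{Hitchin subgroups}\label{subsec:pos}

Let $G=\SL(d,\R)$, with $N$ upper unitriangular. For the $i$-th simple root we write $\chi_i(n)=n_{i,i+1}\in\R$ and $\pi_g^i$. Let $N_{>0}$ be the semigroup of elements of $N$ all of whose minors are positive, except those that vanish identically on $N$. Every element of $N_{>0}$ is a product of matrices $1+tE_{i,i+1}$ with $t>0$ \cite{Lus}. With $D=\operatorname{diag}(1,-1,1,\dots)$, the map $n\mapsto n^*:=Dn^{-1}D$ is an anti-automorphism of $N$ that preserves $N_{>0}$ and each $\chi_i$.

Let $\Ga$ be Hitchin and $x\in\La$. Cutting the circle at $x$ gives a linear order on $\La\sm\{x\}$. Fix $y_0\in\La\sm\{x\}$. Positivity of the limit map means that there is a basis of $\R^d$ in which $x=P$, $y_0=w_0P$ and, writing $y=n(y)w_0P$,
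\begin{equation}\label{eq:pos}
n(y)^{-1}n(z)\in N_{>0}\qquad\text{whenever } y<z .
\end{equation}
The definition gives such a basis for each finite tuple. One basis serves for all tuples, because its signs are determined by any single pair $y<z$. Changing the basis by $D$ gives \eqref{eq:pos} for the reverse order.

By \eqref{eq:pos}, each function $y\mapsto\chi_i(n(y))$ is strictly increasing. If $y_1<y_2<y_3$, then the values near $\chi_i(n(y_2))$ are taken only on $[y_1,y_3]$, which is compact and does not contain $x$. So Hitchin subgroups are hyperconvex and unfolded.

\subsection{Further examples}\label{subsec:ex}

We justify Example \ref{ex}. The condition $\pi_g^\alpha(y)\ne\pi_g^\alpha(z)$ is open and $G$-invariant on triples $(g^+,y,z)$ of pairwise opposite flags. An Anosov group acts cocompactly on triples of distinct limit points, and its limit map varies continuously with the representation \cite{GW}. So hyperconvexity is an open condition.

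For a Hitchin representation of a closed surface group into a split group, the limit map is positive \cite{FG}, and each $\chi_\alpha$ is positive on Lusztig's semigroup. This gives hyperconvexity, which persists in the complexification. In a product of rank one groups, $\pi_g^\alpha$ is the projection to one factor, and this projection separates opposite flags.

Finally, let $g_1,\dots,g_r$ be loxodromic elements whose $2r$ attracting and repelling flags are pairwise opposite. For large $m$, the group $\langle g_1^m,\dots,g_r^m\rangle$ is free and Borel Anosov \cite[Theorem 7.40]{KLP2}, \cite[Theorem 1.5]{DKL}. By ping-pong, the limit flag of an infinite reduced word is close to the attracting flag of its first letter. Any three distinct boundary points can be translated so that their first letters are distinct. Hence, for large $m$, the group is hyperconvex as soon as every triple of the $2r$ flags satisfies the condition above for all $\alpha$. This holds for flags in general position.

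\section{Closed orbits for Hitchin subgroups}\label{sec:closed}

In this section $\Ga<G=\SL(d,\R)$ is Hitchin. Fix $x\in\La$ and coordinates as in \eqref{eq:pos}.

For $1\le k<d$, order the $k$-element subsets of $\{1,\dots,d\}$ componentwise. Let $e_I$ be the corresponding basis of $\bigwedge^k\R^d$, and put $[k]=\{1,\dots,k\}$. For $y\in\La\sm\{x\}$, let $\ell_y(v)$ be the coefficient of $e_{[k]}$ in $n(y)^{-1}v$. Up to a scalar, $\ell_y$ is the linear form $v\mapsto v\wedge y^{d-k}$.

\begin{lemma}\label{lem:minors}
If $J<I$, then $\ell_y(e_J)/\ell_y(e_I)\to0$ as $y\to x$ in $\La\sm\{x\}$.
\end{lemma}

\begin{proof}
Changing the basis by $D$ does not affect $|\ell_y(e_I)|$. So it suffices to let $y$ increase to $x$, with $y>y_0$.

We first show that $\chi_i(n(y))\to\infty$ for each $i$. Let $z_L$ be the coordinates of $n(y)(e_{d-i+1}\wedge\dots\wedge e_d)$, and put $[i]'=\{1,\dots,i-1,i+1\}$. Write $n(y)$ as a product of matrices $1+tE_{l,l+1}$ with $t>0$, and apply them one at a time. No coordinate ever decreases. The $[i]$-coordinate starts at $0$. It changes only when $l=i$, and then by $t$ times the current $[i]'$-coordinate. The sum of these $t$ is $\chi_i(n(y))$, so
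$$z_{[i]}\le\chi_i(n(y))\,z_{[i]'}.$$
Since $y^i\to x^i$, we have $z_{[i]'}/z_{[i]}\to0$. Hence $\chi_i(n(y))\to\infty$.

Let $\Delta_{L,I}$ denote the minor with rows $L$ and columns $I$. Put
$$p_I(y)=|\ell_y(e_I)|=\Delta_{[k],I}(n(y)^*)>0 .$$
We prove by induction on $I$ that $p_J(y)=o(p_I(y))$ for all $J<I$. By the induction hypothesis, it suffices to treat the case where $J$ is obtained from $I$ by replacing $i+1$ with $i$. In that case $\Delta_{J,I}=\chi_i$ on $N$.

Fix $y_1>y_0$. For $y>y_1$, write $n(y)=n(y_1)u$ with $u\in N_{>0}$, so that $n(y)^*=u^*n(y_1)^*$. All terms in the Cauchy--Binet formula for this product are non-negative. Hence
$$p_I(y)\ge\Delta_{[k],J}(u^*)\,\chi_i(n(y_1)).$$
Next apply the Cauchy--Binet formula to $u^*=n(y)^*(n(y_1)^*)^{-1}$, with $y_1$ fixed. By the induction hypothesis for $J$,
$$\Delta_{[k],J}(u^*)=p_J(y)+O\Big(\sum_{L<J}p_L(y)\Big)=(1+o(1))\,p_J(y).$$
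Thus $\liminf p_I(y)/p_J(y)\ge\chi_i(n(y_1))$. Letting $y_1$ increase to $x$ completes the induction.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $g\in G$ with $g^+\ne x$. Then there is $k$ such that $\pi_g^k(y)$ has a finite limit as $y\to x$ through points of $\La$ opposite to $g^+$.
\end{lemma}

\begin{proof}
If $x$ is opposite to $g^+$, this follows from continuity. Otherwise the points $y$ in question differ from $x$. Multiplying $g$ on the right by an element of $P$, we may assume that $g=n_0w$, where $n_0\in N$ and $w$ is a signed permutation matrix whose permutation is not the identity. Choose $k$ with $w(k)>w(k+1)$. Put $I=w([k])$ and $J=w([k]')$, so that $J<I$.

If $y=(gm)^-$ with $m\in N$, then $\ell_y(gv)$ is a fixed non-zero multiple of the coefficient of $e_{[k]}$ in $m^{-1}v$. This coefficient is $1$ for $v=e_{[k]}$ and $-\chi_k(m)$ for $v=e_{[k]'}$. Therefore
$$\pi_g^k(y)=\pm\frac{\ell_y(n_0e_J)}{\ell_y(n_0e_I)}.$$
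Both $n_0e_J$ and $n_0e_I-e_I$ are combinations of the vectors $e_L$ with $L<I$. By Lemma \ref{lem:minors}, the quotient tends to $0$.
\end{proof}

\begin{theorem}\label{thm:proper}
Let $\Ga$ be a Zariski dense Hitchin subgroup, and let $g^+\notin\La$. Then the orbit map $\Ga\to G/N$, $\ga\mapsto\ga gN$, is proper.
\end{theorem}

\begin{proof}
Otherwise there are distinct $\ga_j\in\Ga$ and elements $u_j\in N$ such that $g_j:=\ga_jgu_j$ converges to some $g'\in G$. Passing to a subsequence, we find $x,x'\in\La$ with $\ga_j^{-1}y\to x$ for all $y\in\La\sm\{x'\}$. Since $x\ne g^+$, Lemma \ref{lem:limit} provides an index $k$.

The function $\pi^k_{g'}$ is regular and non-constant on a Zariski open subset of $\F$, and $\La$ is Zariski dense. So there are $y,z\in\La\sm\{x'\}$, both opposite to $g'^+$, with $\pi^k_{g'}(y)\ne\pi^k_{g'}(z)$. For large $j$, the flags $\ga_j^{-1}y$ and $\ga_j^{-1}z$ are opposite to $g^+$, and
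$$\pi^k_g(\ga_j^{-1}y)-\pi^k_g(\ga_j^{-1}z)=\pi^k_{g_j}(y)-\pi^k_{g_j}(z).$$
The left side tends to $0$ by Lemma \ref{lem:limit}. The right side tends to $\pi^k_{g'}(y)-\pi^k_{g'}(z)\ne0$. This is a contradiction.
\end{proof}

\section{Boundary maps}\label{sec:boundary}

We return to an arbitrary $G$ and a Borel transverse subgroup $\Ga$. Let $\mu$ be a $\Ga$-quasi-invariant ergodic measure on $G/N$. A Borel fundamental domain for $\Ga$ in $G$ gives a Borel map $c:G\to\Ga$ with $c(\ga g)=\ga c(g)$.

The first lemma is the usual consequence of amenability \cite[Section 4.3]{Zim}. We include the proof because $\mu$ is arbitrary.

\begin{lemma}\label{lem:amen}
There is a measurable equivariant map $m:G/N\to\Prob(\La)$.
\end{lemma}

\begin{proof}
Choose a continuous section $s:G/N\to G$, a left F{\o}lner sequence $(F_i)$ in $N$, and a point $x_0\in\La$. Let $m_i(\xi)$ be the image of the normalized Haar measure of $F_i$ under the map $n\mapsto c(s(\xi)n)x_0$. Given $\ga$ and $\xi$, write $s(\ga\xi)=\ga s(\xi)n_0$ with $n_0\in N$. Then
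$$\|m_i(\ga\xi)-\ga_*m_i(\xi)\|\le\frac{|n_0F_i\,\triangle\,F_i|}{|F_i|}\longrightarrow0 .$$
The maps $m_i$ lie in the unit ball of the dual of $L^1(\mu;C(\La))$. Let $m$ be a weak-$*$ cluster point. It takes values in $\Prob(\La)$ almost everywhere. Each element of $\Ga$ acts weak-$*$ continuously on this dual, so dominated convergence shows that $m$ is equivariant.
\end{proof}

\begin{lemma}\label{lem:dirac}
Suppose that $\mu$ is not dissipative. Then there is a measurable equivariant map $b:G/N\to\La$ such that every measurable equivariant map $G/N\to\Prob(\La)$ agrees almost everywhere with $\xi\mapsto\delta_{b(\xi)}$.
\end{lemma}

\begin{proof}
Let $\xi\in G/N$, and let $x,y\in\La$ be distinct. By \eqref{eq:Bruhat}, the pair $(\xi,x)$ determines a coset $gN_w$ with $g^+=x$, and hence the coset $gN$. Since $y$ is opposite to $x$, the pair $(gN,y)$ determines an element $h(\xi,x,y)\in G$ by \eqref{eq:frame}. The map $h$ is Borel and $\Ga$-equivariant.

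Let $m:G/N\to\Prob(\La)$ be measurable and equivariant. Suppose that $m(\xi)$ fails to be a Dirac mass on a set of positive measure. By ergodicity it fails almost everywhere. Then $m(\xi)\otimes m(\xi)$ gives positive mass to the complement of the diagonal. Restrict it to this complement, normalize it, and push it forward by $(x,y)\mapsto c(h(\xi,x,y))$. This defines an equivariant map $G/N\to\Prob(\Ga)$. So $\mu$ is dissipative by Lemma \ref{lem:diss}(1), contrary to our assumption.

Thus every equivariant $m$ takes values in Dirac masses. One such map exists by Lemma \ref{lem:amen}. Any two agree almost everywhere, because their average is also equivariant.
\end{proof}

\begin{theorem}\label{thm:lift}
Suppose that $\mu$ is not dissipative. Then there are $w\in W$ and a quasi-invariant ergodic measure $\lambda$ on $Y_w$ such that $(q_w)_*\lambda=\mu$ and $\lambda$-a.e.\ point is recurrent.

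If $\mu$ is invariant and Radon, then so is $\lambda$. In that case $(w,\lambda)$ is the only pair with $\lambda$ an invariant measure on $Y_w$ and $(q_w)_*\lambda=\mu$.
\end{theorem}

\begin{proof}
Let $\lambda$ be the image of $\mu$ under the injective equivariant map $\xi\mapsto(\xi,b(\xi))$. Like $\mu$, it is quasi-invariant, ergodic and not dissipative. By ergodicity it is carried by one piece $Y_w$ of \eqref{eq:Bruhat}, and $(q_w)_*\lambda=\mu$. Almost every point is recurrent by Lemma \ref{lem:diss}(2).

Suppose that $\mu$ is invariant and Radon. Then $\lambda$ is invariant, and $\lambda(Q)\le\mu(q_w(Q))<\infty$ for every compact $Q\subset Y_w$.

Let $\lambda'$ be an invariant measure on $Y_{w'}$ with $(q_{w'})_*\lambda'=\mu$. Regard it as a measure on $G/N\times\La$ and disintegrate it over $\mu$:
$$\lambda'=\int\delta_\xi\otimes m(\xi)\,d\mu(\xi),\qquad m(\xi)\in\Prob(\La).$$
Both $\lambda'$ and $\mu$ are invariant, so $m$ is equivariant by uniqueness of the disintegration. Lemma \ref{lem:dirac} gives $m=\delta_b$. Hence $\lambda'=\lambda$ and $w'=w$.
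\end{proof}

\section{Measure classifications}\label{sec:MC}

\subsection{Recurrence outside the minimal set}

We use the theorem of Glimm and Effros \cite{Gli,Eff} in the following form. Let a countable group act continuously on a second countable locally compact Hausdorff space. If some orbit is not locally closed, then there is a non-atomic quasi-invariant ergodic measure.

We also use a simple observation. If $\rank G\ge2$, then for $g\in G$ and $\alpha\in\Delta$ the flags $g^+$ and $(gs_\alpha)^+$ are distinct and not opposite. Hence
\begin{equation}\label{eq:two}
g^+\notin\La\qquad\text{or}\qquad(gs_\alpha)^+\notin\La .
\end{equation}
Both $gN$ and $gs_\alpha N$ are continuous equivariant functions of $gU_\alpha$.

\begin{proposition}\label{prop:criterion}
Conditions (1), (2) and (3) of Theorem \ref{thm:criterion} are equivalent, and they hold if $\Ga$ is unfolded.
\end{proposition}

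\begin{proof}
Clearly (3) implies (2). If $\Ga$ is unfolded, then (2) holds by Lemma \ref{lem:fold}.

Assume (1). In rank one, $U_\alpha$ is trivial and (3) is automatic. In higher rank, if $gU_\alpha$ were recurrent, then $gN$ and $gs_\alpha N$ would both be recurrent. This contradicts (1) and \eqref{eq:two}. So (3) holds.

Assume that (1) fails, and let $\xi$ be a recurrent point of the open invariant set $X=\{gN:g^+\notin\La\}$. We claim that $X$ carries a quasi-invariant ergodic measure $\mu$ that is not dissipative. If $\xi$ has infinite stabilizer, take the counting measure on its orbit. Otherwise the orbit of $\xi$ is countable and has no isolated point. By Baire's theorem it is not locally closed, and the Glimm--Effros theorem provides $\mu$.

Apply Theorem \ref{thm:lift} to $\mu$. We have $w\ne e$, because $q_e(Y_e)$ is disjoint from $X$. So some $gN_w$ with $g^+\in\La$ is recurrent. By \eqref{eq:Nw}, $gU_\alpha$ is recurrent for some $\alpha\in\Delta$. Thus (2) fails.
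\end{proof}

\subsection{A measure with pairwise singular translates}

We prove Theorem \ref{thm:counter}. For $G=\SL(3,\R)$, the map $gN\mapsto(ge_1,e_3^*\circ g^{-1})$ identifies $G/N$ with the set of pairs $(v,f)$ of a non-zero vector and a non-zero covector such that $f(v)=0$. The flag of $(v,f)$ is $(\R v,\ker f)$. The group $A$ acts on the right by $(v,f)\mapsto(sv,tf)$, with $s,t>0$.

Let $V=\R e_1+\R e_2$, and let $H=\SL(V)<G$ be the subgroup that preserves $V$ and fixes $e_3$. For $v\in V$, put $v^\perp=\det(v,\cdot,e_3)$. The map
$$\iota:V\sm\{0\}\to G/N,\qquad \iota(v)=(v,\;e_3^*+v^\perp),$$
is proper, injective and $H$-equivariant.

\smallskip
\emph{The group.} Choose hyperbolic elements $a,b\in H$ with four distinct fixed points in $\mathbb P(V)$. They are loxodromic in $G$. Their attracting and repelling flags have the form $(\ell,\ell+\R e_3)$ and are pairwise opposite. Choose a diagonalizable element $c\in G$ with distinct positive eigenvalues, generic enough that the following hold:
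\begin{itemize}
\item $\langle c\rangle$ is Zariski dense in a maximal torus;
\item the attracting and repelling flags of $c$ are opposite to those of $a$ and $b$;
\item no eigenline of $c$ lies in $V$, and $e_3$ is not an eigenvector of $c$.
\end{itemize}
For large $m$, the group $\Ga=\langle a^m,b^m,c^m\rangle$ is free and Borel Anosov, as in Section \ref{subsec:ex}. Moreover, if $x=(x^1,x^2)$ is the limit flag of an infinite reduced word beginning with $c^{\pm m}$, then $x^1\not\subset V$.

The identity component of the Zariski closure of $\Ga$ contains $H$ and a maximal torus. The only proper non-zero $H$-invariant subspaces are $V$ and $\R e_3$, and the torus preserves neither. An irreducible connected subgroup of $\SL(3)$ containing a maximal torus is all of $\SL(3)$. So $\Ga$ is Zariski dense.

\smallskip
\emph{The measure.} Let $\Ga_0=\langle a^m,b^m\rangle$. It is convex cocompact in $H$. Let $C\subset V\sm\{0\}$ be the cone over its limit set in $\mathbb P(V)$. The limit flags of $\Ga_0$ in $\F$ are the flags $(\R v,\R v+\R e_3)$ with $v\in C$. The Burger--Roblin measure of $\Ga_0$ on $C/\pm1$ is Radon, non-atomic and ergodic \cite{Rob}. Let $\mu_0$ be one of the at most two ergodic components of its lift to $C$, and set
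$$\mu=\sum_{\ga\in\Ga/\Ga_0}\ga_*\iota_*\mu_0 .$$
This measure is $\Ga$-invariant and non-atomic. It is ergodic, because an invariant set pulls back under $\iota$ to a $\Ga_0$-invariant set. Since $M$ is finite, the corresponding measure on $\Ga\ba G$ vanishes on every $NM$-orbit.

For $v\in C$, the flag of $\iota(v)$ has the same line as the limit flag $(\R v,\R v+\R e_3)$, but its plane does not contain $e_3$. These two flags are distinct and not opposite, so the first is not in $\La$. Hence $\mu$ gives zero mass to $\E_\Ga$.

\smallskip
\emph{Local finiteness.} It suffices to show that a compact set meets only finitely many of the sets $\ga\iota(C)$, $\ga\in\Ga/\Ga_0$. The non-trivial cosets are represented by the reduced words ending with $c^{\pm m}$. Let $\ga_j$ be distinct words of this form, and let $v_j\in C$. We show that $\ga_j\iota(v_j)$ is unbounded.

After passing to a subsequence, $\ga_j^{-1}$ converges to the limit flag $x$ of an infinite word beginning with $c^{\mp m}$. We may also assume that $\ga_j/\|\ga_j\|$ and $\ga_j^{-1}/\|\ga_j^{-1}\|$ converge. By the Cartan decomposition, the first limit has kernel $x^2$ and the second has image $x^1$. The flag $x$ is opposite to every limit flag of $\Ga_0$, so $x^2\cap C=\emptyset$.

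If $\|v_j\|$ is bounded below along a subsequence, then $\|\ga_jv_j\|\to\infty$ along it. Otherwise $v_j\to0$, so $e_3^*+v_j^\perp\to e_3^*$. Since $e_3^*$ does not vanish on $x^1$, we get $\|(e_3^*+v_j^\perp)\circ\ga_j^{-1}\|\to\infty$. Thus $\mu$ is Radon.

\smallskip
\emph{Singularity of the translates.} Suppose that $\ga\iota(v)=(sv',\,te_3^*+tv'^\perp)$ for some $\ga\in\Ga$, $v,v'\in C$ and $s,t>0$. Distinct points of $\La$ have distinct lines, so $\ga$ maps a limit point of $\Ga_0$ to a limit point of $\Ga_0$. Since $\Ga_0$ is a free factor of $\Ga$, this forces $\ga\in\Ga_0$. Then $\ga v=sv'$ and $e_3^*+sv'^\perp=te_3^*+tv'^\perp$, which gives $s=t=1$. So the translates of $\Ga\iota(C)$ by distinct elements of $A$ are disjoint. This proves Theorem \ref{thm:counter}.\qed

\subsection{Theorems in the introduction}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Lemma \ref{lem:diss}(3), the measure $\mu$ on $G/N$ is not dissipative. Theorem \ref{thm:lift} gives the existence and uniqueness of $(w,\lambda)$ and the ergodicity of $\lambda$. If $w=e$, then $\mu=\lambda$ is supported on $\E_\Ga$. The converse follows from uniqueness, applied to the pair $(e,\mu)$. Finally, $\lambda$-a.e.\ $gN_w$ is recurrent. If $w^{-1}\alpha<0$, then $gU_\alpha$ is recurrent by \eqref{eq:Nw}, and $g^+$ is $\alpha$-folded by Lemma \ref{lem:fold}.
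\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:criterion}]
By Propositions \ref{prop:hyp} and \ref{prop:criterion}, it remains to derive the conclusions of Theorem \ref{thm:main} from conditions (1)--(3) of Theorem \ref{thm:criterion}.

Let $\mu$ be an $N$-invariant ergodic Radon measure. If it is supported on $\E_\Ga$, then Theorem \ref{thm:CK} applies. Otherwise it gives zero mass to $\E_\Ga$, so almost no point is recurrent by condition (1). By Lemma \ref{lem:diss}(2) and (3), $\mu$ is supported on a closed $N$-orbit. Since $M$ is compact, the corresponding $NM$-orbit is closed.

If $U$ is a closed subgroup of $U_\alpha$, then $G/U$ has no recurrent point by condition (3), and the same lemma applies. A non-maximal horospherical subgroup is conjugate to such a $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hitchin}]
(1) If $g^+\notin\La$, then $[g]N$ is closed by Theorem \ref{thm:proper}. If $g^+$ is parabolic, then $[g]NM$ is closed by Theorem \ref{thm:CK}. In that case the countable set $\Ga gNM$ is closed in $G/NM$, hence discrete. Since $M$ is finite, $[g]N$ is closed as well.

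Every closed $N$-orbit carries an invariant ergodic Radon measure, unique up to a scalar. Burger--Roblin components vanish on $N$-orbits. So by Theorem \ref{thm:CK}, no orbit with $g^+$ conical is closed.

Hitchin subgroups are unfolded by Section \ref{subsec:pos}, so Theorem \ref{thm:main} applies. A closed $NM$-orbit is a finite union of closed $N$-orbits, and the list of measures follows.

(2) We may assume $U<U_\alpha$. For $g\in G$, by \eqref{eq:two} and Theorem \ref{thm:proper}, at least one of the maps $\ga\mapsto\ga gN$ and $\ga\mapsto\ga gs_\alpha N$ is proper. Both factor through $\ga\mapsto\ga gU$, which is therefore proper. So every $U$-orbit is closed and carries an invariant ergodic Radon measure. By Theorem \ref{thm:main}(2), there are no others.
\end{proof}

\begin{thebibliography}{LLLO23}

\bibitem[Ada96]{Ada} S. Adams, \emph{Reduction of cocycles with hyperbolic targets}, Ergodic Theory Dynam. Systems 16 (1996).

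\bibitem[Ben97]{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem[Bur90]{Bur} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990), 779--803.

\bibitem[CZZ22]{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Cusped Hitchin representations and Anosov representations of geometrically finite Fuchsian groups}, Adv. Math. 404 (2022), 108439.

\bibitem[CK25]{CK0} I. Choi and D. M. Kim, \emph{Classification of horospherical invariant measures in higher rank: Teaser}, arXiv:2510.23365.

\bibitem[CK26]{CK} I. Choi and D. M. Kim, \emph{Classification of horospherical invariant measures in higher rank: The Full Story}, arXiv:2601.22668.

\bibitem[Dan81]{Dani} S. G. Dani, \emph{Invariant measures and minimal sets of horospherical flows}, Invent. Math. 64 (1981), 357--385.

\bibitem[DKL18]{DKL} S. Dey, M. Kapovich and B. Leeb, \emph{A combination theorem for Anosov subgroups}, arXiv:1805.07374.

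\bibitem[ELO23]{ELO} S. Edwards, M. Lee and H. Oh, \emph{Anosov groups: local mixing, counting and equidistribution}, Geom. Topol. 27 (2023), 513--573.

\bibitem[Eff65]{Eff} E. G. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. 81 (1965), 38--55.

\bibitem[FPV24]{FPV} J. Farre, B. Pozzetti and G. Viaggi, \emph{Geometry of hyperconvex representations of surface groups}, arXiv:2407.20071.

\bibitem[FG06]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006), 1--211.

\bibitem[Fur73]{Fur} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973, 95--115.

\bibitem[Gli61]{Gli} J. Glimm, \emph{Locally compact transformation groups}, Trans. Amer. Math. Soc. 101 (1961), 124--138.

\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

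\bibitem[KLP14]{KLP2} M. Kapovich, B. Leeb and J. Porti, \emph{Morse actions of discrete groups on symmetric space}, arXiv:1403.7671.

\bibitem[KLP17]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017), 808--898.

\bibitem[Kim24]{Kim} D. M. Kim, \emph{Conformal measure rigidity and ergodicity of horospherical foliations}, arXiv:2404.13727.

\bibitem[Lab06]{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

\bibitem[LLLO23]{LLLO} O. Landesberg, M. Lee, E. Lindenstrauss and H. Oh, \emph{Horospherical invariant measures and a rank dichotomy for Anosov groups}, J. Mod. Dyn. 19 (2023), 331--362.

\bibitem[LO22]{LO3} M. Lee and H. Oh, \emph{Dichotomy and measures on limit sets of Anosov groups}, arXiv:2203.06794.

\bibitem[LO23]{LO1} M. Lee and H. Oh, \emph{Invariant measures for horospherical actions and Anosov groups}, Int. Math. Res. Not. (2023), 16226--16295.

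\bibitem[LO24]{LO2} M. Lee and H. Oh, \emph{Ergodic decompositions of geometric measures on Anosov homogeneous spaces}, Israel J. Math. 260 (2024), 195--234.

\bibitem[Lus94]{Lus} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994, 531--568.

\bibitem[PSW19]{PSW} B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Conformality for a robust class of non-conformal attractors}, arXiv:1902.01303.

\bibitem[Rat91]{Rat} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.

\bibitem[Rob03]{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[Vee77]{Vee} W. A. Veech, \emph{Unique ergodicity of horospherical flows}, Amer. J. Math. 99 (1977), 827--859.

\bibitem[Win15]{Win} D. Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015), 467--507.

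\bibitem[Zim84]{Zim} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
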